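\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\renewcommand\labelenumi{\textup{(\arabic{enumi})}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{\bfseries Singularity of invasion percolation with respect to the incipient infinite cluster in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the laws of the invasion percolation cluster and the incipient infinite cluster on $\Z^d$ are mutually singular for every $d\ge2$. This was known for planar lattices and for regular trees. The proof applies to every quasi-transitive graph, other than a tree, on which the volume of the critical cluster has a power-law tail bound.
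\end{abstract}

\section{Introduction}
There are two classical ways to obtain an infinite cluster with the geometry of critical percolation. The incipient infinite cluster (IIC)~\cite{Ke86} is the critical cluster conditioned to be infinite. The invasion percolation cluster~\cite{WW83} is grown by a greedy rule that has no parameter. On $\Z^2$, the invasion cluster looks locally like the IIC far from the origin~\cite{Ja03}. Nevertheless, Angel, Goodman, den Hollander and Slade~\cite{AGHS08} found that the two laws are mutually singular on regular trees. They expected the discrepancy to persist on $\Z^d$, and they proposed the extension of their results to $d>6$ as a problem, pointing out that the lace expansion is hard to apply to invasion. Damron, Sapozhnikov and V\'agv\"olgyi~\cite{DSV09} proved the singularity for $d=2$ by using planar near-critical estimates. To our knowledge, it has not been proved for any $d\ge3$.

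Here we prove the singularity for all $d\ge2$ and for many other graphs. The only quantitative input is a power-law upper bound, with an arbitrary exponent, for the tail of the critical cluster volume. Such a bound is well established for $d=2$ and $d\ge11$, and it was obtained for $3\le d\le10$ in the recent preprint~\cite{Poly26}. We single out certain edges whose states have no effect on connectivity. In the IIC, these are open independently with probability $p_c$. In the invasion cluster, they are open with slightly larger probabilities, which are random and cannot be read off from the cluster. We show that, on average over dyadic scales, the excess is at least of the order of the statistical error. As in Kakutani's theorem~\cite{Ka48}, these discrepancies add up to singularity. Counting open and closed sites was used to prove a singularity of near-critical interfaces by Nolin and Werner~\cite{NW09}. Our lower bound for the excess adapts the change of measure along a cluster exploration, which goes back to Newman~\cite{Ne86}; see also~\cite{DM23}.

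Section~2 contains the definitions and the statements. The lemmas are collected in Section~3, and the theorems are proved in Section~4. Section~5 consists of a few further remarks.

\section{Framework and statement of theorems}
Let $G=(V,E)$ be an infinite, connected, locally finite simple graph. We assume that $G$ is quasi-transitive, that is, its automorphism group has finitely many orbits on $V$. We fix $o\in V$. Let $\Delta$ be the maximal degree, and let $B(x,r)$ be the set of vertices at graph distance at most $r$ from $x$. An edge \emph{touches} a subgraph if at least one of its endpoints is a vertex of that subgraph.

We identify $\Omega=\{0,1\}^E$ with the set of all subsets of $E$. A \emph{cluster} is a connected subgraph of $G$ that contains $o$. It is determined by its edge set, and so we regard it as an element of $\Omega$. For $\omega\in\Omega$, let $C=C(\omega)$ be the open cluster of $o$, and let $|C|$ be its number of edges. Let $\P_p$ be the law of Bernoulli bond percolation with parameter $p$, and let $p_c>0$ be the critical probability. We set
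\[
\pi(n)=\P_{p_c}(|C|\ge n),\qquad \sigma^2=p_c(1-p_c).
\]

We first recall invasion percolation. Let $U=\{U(e)\}_{e\in E}$ be independent uniform random variables on $(0,1)$, called labels, under a probability measure $\P$. Let $I_0$ consist of the single vertex $o$. For $t\ge1$, let $e_t$ be the edge of smallest label among the edges that touch $I_{t-1}$ and do not belong to it, and obtain $I_t$ by adding $e_t$ and its endpoints to $I_{t-1}$. The \emph{invasion cluster} is $I=\bigcup_{t}I_t$. Define
\[
\tau_t=\sup_{s\ge t}U(e_s),\qquad t\ge1.
\]
H\"aggstr\"om, Peres and Schonmann~\cite{HPS99}, extending~\cite{CCN85}, proved that on a quasi-transitive graph, for each $p>p_c$, almost surely only finitely many invaded edges have labels larger than $p$. In other words,
\begin{equation}\label{eq:HPS}
\lim_{t\to\infty}\tau_t\le p_c\quad\P\text{-a.s.}
\end{equation}

Next, we define the IIC in a way that does not require the existence of a particular limit. We call a probability measure $\nu$ on $\Omega$ an \emph{IIC measure} if $\nu(|C|=\infty)=1$ and $\nu$ is the weak limit of probability measures of the form
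\begin{equation}\label{eq:IIC}
\nu_n(d\omega)=F_n(\omega)\,\P_{p_n}(d\omega),
\end{equation}
where $p_n\to p_c$ and each $F_n\ge0$ is a measurable function of the vertex set of $C(\omega)$.

\begin{remark}
Each of the following families has the form \eqref{eq:IIC}:
\begin{itemize}
\item $\P_{p_c}$ conditioned on the event that $C$ leaves $B(o,n)$, or that $C$ has at least $n$ vertices, as $n\to\infty$;
\item $\P_{p_c}$ conditioned on $x\in C$, as $x\to\infty$;
\item $\P_p$ conditioned on $|C|=\infty$, as $p\downarrow p_c$;
\item $\P_p$ biased by the number of vertices of $C$, as $p\uparrow p_c$.
\end{itemize}
In each case and for each $r$, the probability of the cylinder event that $C$ leaves $B(o,r)$ tends to one. Hence every subsequential limit is an IIC measure. In particular, IIC measures exist, and the measures constructed by Kesten~\cite{Ke86} and by van der Hofstad and J\'arai~\cite{HJ04} are among them.
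\end{remark}

We use the following two conditions on $G$.
\begin{enumerate}
\item[(H1)] $G$ contains a cycle.
\item[(H2)] There exist $a,c_0>0$ such that $\pi(n)\le c_0n^{-a}$ for all $n\ge1$.
\end{enumerate}
Under (H2), there is no infinite open cluster at $p_c$, and therefore $p_c<1$.

\begin{theorem}\label{th:main}
Suppose that \textup{(H1)} and \textup{(H2)} hold. Then there is a Borel set $\cS\subset\Omega$ such that $\P(I\in\cS)=1$ and $\nu(C\in\cS)=0$ for every IIC measure $\nu$.
\end{theorem}

The set $\cS$ is given explicitly in \eqref{eq:S}. The proof relies on the next theorem, which limits how fast the invasion can approach the critical point.

\begin{theorem}\label{th:rate}
Suppose that \textup{(H2)} holds. Then there is a constant $c>0$ such that
\[
\liminf_{K\to\infty}\frac1K\sum_{k=0}^{K-1}2^k(\tau_{2^k}-p_c)^2\ge c\quad\P\text{-a.s.}
\]
In particular, $\limsup_{t\to\infty}t(\tau_t-p_c)^2\ge c$ almost surely.
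\end{theorem}

The conditions are satisfied in the following cases.

\begin{example}
Let $G$ be the nearest-neighbor lattice $\Z^d$ with $d\ge2$. Condition (H1) is clear. A cluster with $n$ edges reaches a distance at least of order $n^{1/d}$, so (H2) follows from the one-arm bound
\begin{equation}\label{eq:arm}
\P_{p_c}\bigl(C\text{ leaves }B(o,r)\bigr)\le c_1r^{-c_2},\qquad r\ge1,
\end{equation}
where $c_1,c_2>0$ may depend on $d$. For $d=2$, this bound is a consequence of the Russo--Seymour--Welsh theory; see~\cite[Chapter~11]{Gr99}. For $d\ge11$, (H2) holds with $a=1/2$ by~\cite{BA91,HS90,FH17}. For $3\le d\le10$, \eqref{eq:arm} is the main result of~\cite{Poly26}. This is the only place where that preprint is used. Theorem~\ref{th:main} now gives the following.
\end{example}

\begin{corollary}
For every $d\ge2$ and every IIC measure $\nu$ on $\Z^d$, the law of $I$ and the law of $C$ under $\nu$ are mutually singular.
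\end{corollary}

\begin{example}
Condition (H2) holds on every transitive graph of exponential growth, by~\cite{Hu20a} in the unimodular case and by~\cite{Hu20b} in the nonunimodular case. Thus Theorem~\ref{th:main} applies to all such graphs other than the regular trees, which are the subject of~\cite{AGHS08}. It also applies to the slabs $\Z^2\times\{0,\dots,k\}$, for which \eqref{eq:arm} is proved in~\cite{NTW17}.
\end{example}

\section{Preliminary lemmas}
We assume (H2) throughout this section.

We begin with the decomposition of $I$ into ponds and outlets. It is well known (see, e.g., \cite{BJV07,DSV09}), and we state it in a form that is convenient for changing labels. A \emph{labeling} is an injective map $u\colon E\to(0,1)$. A \emph{pond decomposition} for $u$ is a sequence $\{(P_k,b_k)\}_{k\ge1}$ with the following properties, where $w_k=u(b_k)$.
\begin{enumerate}
\item[(i)] The $P_k$ are finite, connected, pairwise vertex-disjoint subgraphs with $o\in P_1$, and $b_k$ is an edge joining $P_k$ to $P_{k+1}$.
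\item[(ii)] $w_1>w_2>\cdots$.
\item[(iii)] Every edge of $P_k$ has label smaller than $w_k$. Every other edge that touches $P_k$, except for $b_k$ and (when $k\ge2$) $b_{k-1}$, has label larger than $w_k$.
\end{enumerate}

\begin{lemma}\label{lem:pond}
\begin{enumerate}
\item Suppose that $u$ has a pond decomposition. Then the invasion with labels $u$ takes the edges of $P_1$, then $b_1$, then the edges of $P_2$, then $b_2$, and so on. The $b_k$ are exactly the edges $e_t$ with $u(e_t)=\tau_t$. In particular, the decomposition is unique.
\item Almost surely, $U$ has a pond decomposition, and $w_k\downarrow p_c$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that the invasion has taken exactly $P_1,b_1,\dots,P_{k-1},b_{k-1}$. By (ii) and (iii), the remaining edges that touch $P_1,\dots,P_{k-1}$ have labels larger than $w_k$. Since $P_k$ is connected, one of its edges is available as long as $P_k$ has not been entirely invaded. By (iii), such an edge is preferred to every available edge outside $P_k$. Once $P_k$ has been invaded, $b_k$ is the available edge of smallest label. The first claim follows by induction, and the second follows from (ii) and (iii).

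(2) If $\tau_t\le p_c$ for some $t$, then one of the finitely many vertices of $I_{t-1}$ lies in an infinite connected set of edges with labels at most $p_c$. This has probability zero. By \eqref{eq:HPS}, we therefore have $\tau_t>p_c$ for all $t$ and $\tau_t\downarrow p_c$ almost surely. Consequently, each supremum $\tau_t$ is attained, and there are infinitely many times $T_1<T_2<\cdots$ at which $U(e_t)=\tau_t$. Put $T_0=0$, $b_k=e_{T_k}$ and $w_k=U(b_k)$. Then (ii) holds, and
\begin{equation}\label{eq:tau}
\tau_t=w_k\quad\text{for }T_{k-1}<t\le T_k.
\end{equation}
Every edge other than $b_k$ that is available at step $T_k$ has label larger than $w_k$, and so it is never invaded. Thus no edge invaded after time $T_k$ touches $I_{T_k-1}$. It follows that $b_k$ leads to a new vertex, and that this vertex and the edges $e_t$ with $T_k<t<T_{k+1}$ form a connected graph $P_{k+1}$ that is vertex-disjoint from $I_{T_k-1}$. With $P_1=I_{T_1-1}$, properties (i) and (iii) hold.
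\end{proof}

For a vertex $x$ of $P_k$, we call $w(x):=w_k$ the \emph{level} of $x$. From \eqref{eq:tau},
\begin{equation}\label{eq:level}
w(x)\ge\tau_t\quad\text{for every vertex $x$ of }I_{t-1}.
\end{equation}

The next lemma compares the invasion with critical percolation.

\begin{lemma}\label{lem:tilt}
For all $n\ge1$ and all real numbers $s_1\ge s_2\ge\dots\ge s_n\ge0$,
\[
\P\bigl(U(e_t)\le p_c+s_t\text{ for all }t\le n\bigr)
\le\pi(n)^{1/2}\exp\Biggl(\frac{\Delta}{2\sigma^2}\sum_{t=1}^ns_t^2\Biggr).
\]
\end{lemma}
\begin{proof}
We may assume that $p_c+s_1<1$. Otherwise, we replace $s_t$ by $\min\{s_t,1-p_c-\varepsilon\}$ and let $\varepsilon\downarrow0$. Let $D$ be the event on the left-hand side.

List the edges that touch $I$ as $g_1,g_2,\dots$ in the order in which they first touch $I_t$, breaking ties by a fixed ordering of $E$. Put $Y_i=U(g_i)$. The edge $g_i$ is a function of $Y_1,\dots,Y_{i-1}$ and is different from $g_1,\dots,g_{i-1}$. Hence the $Y_i$ are independent and uniform on $(0,1)$. Since $I_{t-1}$ has at most $t$ vertices,
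\begin{equation}\label{eq:list}
e_t\in\{g_1,\dots,g_{\Delta t}\}.
\end{equation}
For $i\le \Delta n$, let $r_i=p_c+s_{\lceil i/\Delta\rceil}$ and $X_i=\one\{Y_i\le r_i\}$. If $g_i=e_t$ with $t\le n$, then $\lceil i/\Delta\rceil\le t$ by \eqref{eq:list}, so that $p_c+s_t\le r_i$. Therefore, on $D$, we have $X_i=1$ whenever $g_i$ is an edge of $I_n$.

Define a probability measure $\Q$ by $d\Q=L\,d\P$, where
\[
L=\prod_{i=1}^{\Delta n}\Bigl(\frac{p_c}{r_i}\Bigr)^{X_i}\Bigl(\frac{1-p_c}{1-r_i}\Bigr)^{1-X_i}.
\]
Under $\Q$, the $Y_i$ are still independent, and $\Q(X_i=1)=p_c$. For $i\le\Delta n$, declare $g_i$ open if $X_i=1$ and closed otherwise. Open all the remaining edges independently with probability $p_c$, using additional randomness. Each $X_i$ is independent of $Y_1,\dots,Y_{i-1}$, which determine $g_i$ and all the states assigned before it. Hence the resulting configuration has law $\P_{p_c}$. On $D$, its open cluster of $o$ contains $I_n$. This shows that $\Q(D)\le\pi(n)$. Moreover,
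\[
\E^{\Q}[L^{-2}]=\prod_{i=1}^{\Delta n}\Bigl(1+\frac{(r_i-p_c)^2}{\sigma^2}\Bigr)
\le\exp\Biggl(\frac{\Delta}{\sigma^2}\sum_{t=1}^ns_t^2\Biggr).
\]
The claim follows by applying the Cauchy--Schwarz inequality to $\P(D)=\E^{\Q}[\one_DL^{-1}]$.
\end{proof}

We now assume (H1) as well and define the edges that will be counted. By quasi-transitivity, there is $R\in\N$ such that every ball $B(x,R)$ contains a cycle. Take a maximal set of vertices $\{x_0,x_1,x_2,\dots\}$ with $x_0=o$ and with mutual distances larger than $2R+2$. Assign each vertex to the nearest $x_j$, choosing the smallest index in case of a tie, and let $V_j$ be the set of vertices assigned to $x_j$. We call $V_j$ a \emph{cell}. The cells partition $V$, and
\[
B(x_j,R+1)\subset V_j\subset B(x_j,2R+2).
\]
In particular, there is a constant $M$ such that every cell has at most $M$ vertices. Each cell is connected, because it contains every geodesic from $x_j$ to any of its vertices. For each $j\ge1$, we fix a cycle $\gamma_j$ in $B(x_j,R)$ and an edge $f_j$ of $\gamma_j$. Every edge that touches $\gamma_j$ has both endpoints in $V_j$.

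Let $A$ be an infinite cluster. We say that $f_j$ is a \emph{probe} of $A$ if
\begin{itemize}
\item $A$ contains the path $\gamma_j\setminus\{f_j\}$, and
\item exactly one vertex of $\gamma_j$, denoted by $v_j$, is incident to an edge of $A\setminus\gamma_j$.
\end{itemize}
A probe may or may not belong to $A$. The \emph{skeleton} $A^\circ$ is obtained from $A$ by deleting all its probes. It is a cluster with the same vertices as $A$. The two conditions above do not involve the state of any $f_i$, so $A^\circ$ also has the same probes as $A$.

An edge $b$ of $A$ is a \emph{bridge} if the component $A_b$ of $o$ in $A\setminus\{b\}$ is finite. If $f_j$ is a probe, then an infinite self-avoiding path in $A$ from $o$ cannot use an edge of $\gamma_j$, since it would have to visit $v_j$ twice. Such a path exists, and hence
\begin{equation}\label{eq:nobridge}
\text{if $f_j$ is a probe, then no edge of $\gamma_j$ is a bridge.}
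\end{equation}
If $b$ lies on none of these cycles, then deleting the probes does not change the connectivity of $A\setminus\{b\}$. Thus $A$ and $A^\circ$ have the same bridges $b$, and the corresponding components have the same vertices.

The \emph{depth} of a probe $f_j$ is the smallest number of vertices of $A_b$ over all bridges $b$ with $v_j\in A_b$, with $\min\emptyset=\infty$. For each $m$, only finitely many probes have depth at most $m$. We call $A$ \emph{regular} if it has infinitely many probes and all of them have finite depth. In this case, we enumerate the probes as $\varphi_1,\varphi_2,\dots$ in order of increasing depth, breaking ties by the index $j$, and we define
\[
\xi_i(A)=\one\{\varphi_i\in A\},\qquad \xi(A)=\{\xi_i(A)\}_{i\ge1}.
\]
Both the regularity of $A$ and the sequence $\{\varphi_i\}$ are determined by $A^\circ$.

\begin{lemma}\label{lem:IIC}
Let $\nu$ be an IIC measure. Conditionally on $C^\circ$, on the event that $C$ is regular, the $\xi_i(C)$ are independent Bernoulli variables with mean $p_c$.
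\end{lemma}
\begin{proof}
Let $H_j$ be the event that all edges of $\gamma_j\setminus\{f_j\}$ are open. On $H_j$, the vertex set of $C$ does not depend on the state of $f_j$, and so neither does $F_n$ in \eqref{eq:IIC}. For a cylinder event $D$ that does not depend on $f_j$, it follows that
\[
\nu_n(D\cap H_j\cap\{f_j\text{ is open}\})=p_n\,\nu_n(D\cap H_j).
\]
Letting $n\to\infty$, we obtain
\begin{equation}\label{eq:flip}
\nu(D\cap H_j\cap\{f_j\text{ is open}\})=p_c\,\nu(D\cap H_j).
\end{equation}
By the monotone class theorem, this holds for all Borel sets $D$ that do not depend on $f_j$.

Let $J\subset\N$ be finite, and let $S$ be a Borel set of skeletons for each of which all $f_j$, $j\in J$, are probes. For $j\in J$, the event $\{|C|=\infty,\ C^\circ\in S\}$ is contained in $H_j$ and does not depend on $f_j$. On this event, $f_j$ is open if and only if $f_j\in C$. Applying \eqref{eq:flip} once for each $j\in J$ gives
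\[
\nu\bigl(C^\circ\in S,\ f_j\in C\text{ for all }j\in J\bigr)=p_c^{\#J}\,\nu(C^\circ\in S).
\]
Since the enumeration of the probes is a function of $C^\circ$, the claim follows.
\end{proof}

For the invasion cluster, the \emph{level} of a probe $f_j$ is defined as $w(v_j)$.

\begin{lemma}\label{lem:density}
There is a constant $l\in\N$ such that the following holds almost surely. The cluster $I$ is regular, the levels $q_i$ of its probes $\varphi_i$ satisfy $q_i\downarrow p_c$, and
\[
q_i\ge\tau_{2^li}\quad\text{for all sufficiently large }i.
\]
\end{lemma}
\begin{proof}
We first count the probes. Suppose that the invasion enters a cell $V_j$, $j\ge1$, for the first time at a vertex $y$. Since $y$ has a neighbor outside $V_j$, it does not lie on $\gamma_j$. Choose, by a deterministic rule, a self-avoiding path $\zeta$ in $V_j$ from $y$ to $\gamma_j$ that meets $\gamma_j$ only at its last vertex. We call the cell \emph{successful} if
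\begin{itemize}
\item all edges of $\zeta$ and of $\gamma_j\setminus\{f_j\}$ have labels smaller than $p_c$, and
\item all edges outside $\zeta\cup\gamma_j$ that touch $\gamma_j$ have labels larger than $(1+p_c)/2$.
\end{itemize}
These requirements concern at most $\Delta M$ edges, each with both endpoints in $V_j$. Up to and including the step at which it enters $V_j$, the invasion compares only labels of edges that have an endpoint outside $V_j$. Hence the event that $V_j$ is the $m$-th cell entered, that it is entered at $y$, and that the earlier cells have prescribed outcomes, is independent of the labels inside $V_j$. Given the earlier outcomes, the $m$-th cell is therefore successful with probability at least
\[
\rho:=\min\{p_c,(1-p_c)/2\}^{\Delta M}.
\]
By comparison with independent trials, the lower limit of the proportion of successes among the first $m$ cells is almost surely at least $\rho$.

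By Lemma~\ref{lem:pond}, an edge with label smaller than $p_c$ that touches a pond belongs to that pond. In a successful cell, $\zeta$ and $\gamma_j\setminus\{f_j\}$ thus lie in the pond of $y$. Only finitely many edges of $I$ have labels larger than $(1+p_c)/2$. Consequently, for all but finitely many successful cells, $f_j$ is a probe of $I$ of level $w(y)$. The graph $I_{t-1}$ has at least $2(t-1)/\Delta$ vertices, so it meets at least $2(t-1)/(\Delta M)$ cells. In view of \eqref{eq:level}, we conclude that almost surely
\begin{equation}\label{eq:count}
\#\{\text{probes of level at least }\tau_t\}\ge\frac{\rho t}{\Delta M}\quad\text{for all sufficiently large }t.
\end{equation}

Next, we compare depths with levels. Let $N_k$ be the number of vertices of $P_1\cup\dots\cup P_k$. Since $b_k$ is a bridge of $I$, a probe $f_j$ with $v_j\in P_k$ has depth at most $N_k$. Together with \eqref{eq:count}, this shows that $I$ is regular. Suppose now that $v_j\in P_{k'}$ with $k'>k$, and let $b$ be a bridge whose finite component contains $v_j$. Then $b$ must belong to the infinite connected graph $P_{k+1}\cup b_{k+1}\cup P_{k+2}\cup\cdots$, for otherwise this graph would be contained in that component. Hence the component contains $P_1,\dots,P_k$ as well as $v_j$, and the depth of $f_j$ is larger than $N_k$.

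The probes are therefore enumerated pond by pond. Since each pond is finite, $q_i\downarrow p_c$. Take $l$ with $2^l\ge\Delta M/\rho$. Then \eqref{eq:count} with $t=2^li$ gives $q_i\ge\tau_{2^li}$ for large $i$.
\end{proof}

Let $\cG$ be the $\sigma$-field generated by the skeleton $I^\circ$ and the level function $w(\cdot)$ on its vertices. The $\varphi_i$ and $q_i$ are $\cG$-measurable.

\begin{lemma}\label{lem:IPC}
Conditionally on $\cG$, the $\xi_i(I)$ are independent Bernoulli variables with means $q_i$.
\end{lemma}
\begin{proof}
Fix a finite set $J\subset\N$. Let $D_J$ be the set of labelings that have a pond decomposition and for which all $f_j$, $j\in J$, are probes of the invasion cluster. Let $u\in D_J$, and let $u'$ be any labeling that agrees with $u$ outside $\{f_j\mid j\in J\}$.

Each $b_k$ is a bridge. By \eqref{eq:nobridge}, for $j\in J$ the cycle $\gamma_j$ contains no $b_k$, and so the path $\gamma_j\setminus\{f_j\}$ lies in a single pond $P_k$. Modify this pond by including $f_j$ if $u'(f_j)<w_k$ and excluding it otherwise. The pond remains connected and keeps the same vertices. After doing this for all $j\in J$, we have a pond decomposition for $u'$. By Lemma~\ref{lem:pond}(1), $u'$ belongs to $D_J$, it has the same skeleton and level function as $u$, and $f_j$ is invaded under $u'$ if and only if $u'(f_j)<w(v_j)$.

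We now integrate over $\{U(f_j)\}_{j\in J}$ with the other labels fixed. For every bounded measurable function $h$, Fubini's theorem gives
\[
\E\Biggl[h(I^\circ,w)\one_{D_J}(U)\prod_{j\in J}\one\{f_j\in I\}\Biggr]
=\E\Biggl[h(I^\circ,w)\one_{D_J}(U)\prod_{j\in J}w(v_j)\Biggr].
\]
The event $\{U\in D_J\}$ belongs to $\cG$ up to a null set, and $J$ is arbitrary. This proves the claim.
\end{proof}

The law of $\xi(I)$ is a mixture of product measures, and a mixture of singular measures need not be singular. We therefore need a test that does not depend on the means $q_i$. For $z=\{z_i\}_{i\ge1}\in\{0,1\}^\N$, define
\[
Z_k(z)=2^{-k/2}\sum_{2^k\le i<2^{k+1}}(z_i-p_c),\qquad
\Lambda(z)=\liminf_{K\to\infty}\frac1K\sum_{k=0}^{K-1}Z_k(z)^2.
\]

\begin{lemma}\label{lem:test}
Let $z_1,z_2,\dots$ be independent Bernoulli variables with deterministic means $q_i\to p_c$, and let $m_k=2^{-k/2}\sum_{2^k\le i<2^{k+1}}(q_i-p_c)$. Then
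\[
\Lambda(z)=\sigma^2+\liminf_{K\to\infty}\frac1K\sum_{k=0}^{K-1}m_k^2\quad\text{a.s.},
\]
where the value $\infty$ is allowed.
\end{lemma}
\begin{proof}
The variables $W_k=Z_k(z)-m_k$ are independent and centered, with $\E[W_k^2]\to\sigma^2$ and $\E[W_k^4]\le1$. By the strong law of large numbers, $K^{-1}\sum_{k<K}W_k^2\to\sigma^2$ almost surely. Put $a_K=K+\sum_{k<K}m_k^2$. Then
\[
\sum_{k\ge1}\frac{m_k^2}{a_{k+1}^2}\le\sum_{k\ge1}\Bigl(\frac1{a_k}-\frac1{a_{k+1}}\Bigr)<\infty,
\]
so $\sum_km_kW_k/a_{k+1}$ converges almost surely. By Kronecker's lemma, $\sum_{k<K}m_kW_k=o(a_K)$. Therefore
\[
\sum_{k<K}Z_k(z)^2=(\sigma^2+o(1))K+(1+o(1))\sum_{k<K}m_k^2\quad\text{a.s.},
\]
which implies the claim.
\end{proof}

\section{Proof of the main results}
For $k\ge0$, let
\[
\delta_k=2^{k/2}(\tau_{2^k}-p_c).
\]
By Lemma~\ref{lem:pond}(2), $\delta_k>0$ almost surely.

\begin{proof}[Proof of Theorem~\ref{th:rate}]
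Let $\eta\in(0,1)$ and $K\ge1$. Let $\cN$ be the set of vectors $\mathbf n=(n_0,\dots,n_{K-1})$ of non-negative integers such that $\sum_kn_k^2\le\eta K$. Each such vector satisfies $\sum_kn_k\le\eta K$, and hence
\begin{equation}\label{eq:entropy}
\#\cN\le\eta^{-\eta K}\sum_{n_0,\dots,n_{K-1}\ge0}\eta^{n_0+\dots+n_{K-1}}=\eta^{-\eta K}(1-\eta)^{-K}.
\end{equation}
For $\mathbf n\in\cN$ and $1\le t<2^K$, define
\[
s_t(\mathbf n)=\min\bigl\{\sqrt\eta\,(n_k+1)2^{-k/2}\bigm| k\ge0,\ 2^k\le t\bigr\}.
\]
This sequence is non-increasing in $t$. Summing over the blocks $2^k\le t<2^{k+1}$, we have
\begin{equation}\label{eq:cost}
\sum_{t=1}^{2^K-1}s_t(\mathbf n)^2\le\eta\sum_{k=0}^{K-1}(n_k+1)^2\le2\eta(\eta K+K)\le4\eta K.
\end{equation}

Suppose that $\sum_{k<K}\delta_k^2\le\eta^2K$, and put $n_k=\lfloor\delta_k/\sqrt\eta\rfloor$. Then $\mathbf n\in\cN$. Moreover, whenever $2^k\le t<2^K$,
\[
U(e_t)\le\tau_{2^k}\le p_c+\sqrt\eta\,(n_k+1)2^{-k/2}.
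\]
Thus $U(e_t)\le p_c+s_t(\mathbf n)$ for all $t<2^K$. We take a union bound over $\cN$ and apply Lemma~\ref{lem:tilt}. By \eqref{eq:entropy} and \eqref{eq:cost},
\[
\P\Biggl(\sum_{k=0}^{K-1}\delta_k^2\le\eta^2K\Biggr)
\le\Biggl(\frac{e^{2\Delta\eta/\sigma^2}}{\eta^{\eta}(1-\eta)}\Biggr)^K\pi(2^K-1)^{1/2}.
\]
The fraction in parentheses tends to $1$ as $\eta\downarrow0$. Fix $\eta$ so that it is at most $2^{a/4}$. By (H2), the right-hand side is then $O(2^{-aK/4})$. The Borel--Cantelli lemma gives the theorem with $c=\eta^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Define the Borel set
\begin{equation}\label{eq:S}
\cS=\bigl\{A\in\Omega\bigm| A\text{ is a regular infinite cluster and }\Lambda(\xi(A))>\sigma^2\bigr\}.
\end{equation}

Let $\nu$ be an IIC measure. By Lemma~\ref{lem:IIC}, we can apply Lemma~\ref{lem:test} with $q_i=p_c$ conditionally on $C^\circ$. It follows that $\Lambda(\xi(C))=\sigma^2$ $\nu$-almost surely on the event that $C$ is regular. Hence $\nu(C\in\cS)=0$.

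We turn to the invasion cluster. By Lemma~\ref{lem:density}, $I$ is almost surely regular and $q_i\to p_c$. The same lemma shows that, for all sufficiently large $k$,
\[
m_k:=2^{-k/2}\sum_{2^k\le i<2^{k+1}}(q_i-p_c)
\ge2^{k/2}\bigl(\tau_{2^{k+l+1}}-p_c\bigr)=2^{-(l+1)/2}\delta_{k+l+1}.
\]
Theorem~\ref{th:rate} therefore yields
\[
\liminf_{K\to\infty}\frac1K\sum_{k=0}^{K-1}m_k^2\ge2^{-l-1}c\quad\P\text{-a.s.}
\]
By Lemma~\ref{lem:IPC}, we can apply Lemma~\ref{lem:test} conditionally on $\cG$. We obtain
\[
\Lambda(\xi(I))\ge\sigma^2+2^{-l-1}c\quad\P\text{-a.s.}
\]
Hence $\P(I\in\cS)=1$.
\end{proof}

\section{Concluding remarks}
\begin{enumerate}
\item The proof uses no property of $\nu$ other than \eqref{eq:flip}. Theorem~\ref{th:main} thus applies to any other construction of the IIC in which an edge that closes an open cycle is open with conditional probability $p_c$.

\item On regular trees, the IIC stochastically dominates the invasion cluster~\cite{AGHS08}. Sapozhnikov~\cite{Sa11} showed that this is false on $\Z^2$. It is in fact false on $\Z^d$ for all $d\ge2$. Let $E_n$ be the set of edges with both endpoints in $[-n,n]^d$, and let $E_n'$ be the set of edges with exactly one endpoint there. If all labels in $E_n$ are smaller than $p$ and all labels in $E_n'$ are larger than $p$, then $E_n\subset I$. Hence $\P(E_n\subset I)\ge p^{\#E_n}(1-p)^{\#E_n'}$ for every $p<1$, which gives $\P(E_n\subset I)=e^{-o(n^d)}$. On the other hand, the box contains at least $c'n^d$ of the cycles $\gamma_j$ for some $c'>0$ and all large $n$. By \eqref{eq:flip}, $\nu(E_n\subset C)\le p_c^{c'n^d}$.

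\item We have regarded clusters as subgraphs, and the set $\cS$ depends on the edges that close short cycles. The argument does not show that the vertex sets of the two clusters have mutually singular laws, or that their scaling limits differ.
\end{enumerate}

\end{document}
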